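\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Piv}{\operatorname{Piv}}
\newcommand{\law}{\mathcal L}

\title{A dimension-free threshold theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fractional Kahn--Kalai theorem locates the threshold $p_c$ of an increasing family up to a factor logarithmic in the size of its minimal members. We prove a stronger statement in which no size parameter appears. For every large $L$, the members of the family split into two classes. The first is ruled out by a fractional first moment bound at density $p_c/L$. A random set of density $p_c/2$ contains a member of the second with probability at most $\exp(-e^{cL})$. The doubly exponential dependence is best possible.

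For an arbitrary hypergraph $G$ with fractional expectation threshold $q$, we show that if $G$ appears in $G^{(k)}(n,p)$ with probability at least $e^{-h}$, where $h\ge2$, then its threshold is at most $p+O(\sqrt{pq}+q\log h)$.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem on the random $k$-uniform hypergraph $G^{(k)}(n,p)$ is to find the density at which it starts to contain a given hypergraph $G$. This is a special case of the following problem. Let $X$ be a finite set, let $X_p$ contain each element of $X$ independently with probability $p$, and let $\mu_p$ be the law of $X_p$. For an increasing family $\F\subseteq2^X$ other than $\emptyset$ and $2^X$, the \emph{threshold} $p_c(\F)$ is the solution of $\mu_p(\F)=1/2$. We write $p_c(G)$ when $\F$ is the property of containing a copy of $G$.

Kahn and Kalai~\cite{KK} conjectured that first moment arguments determine every threshold up to a logarithmic factor. Talagrand~\cite{Tal} proposed a fractional version, based on the following notion.

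\begin{definition}
A function $\lambda:2^X\to[0,\infty)$ \emph{covers} a set $A$ if $\sum_{U\subseteq A}\lambda(U)\ge1$. It is \emph{$q$-small} if $\sum_U\lambda(U)q^{|U|}\le1/2$.
\end{definition}

If a $q$-small function covers all members of $\F$, then $p_c(\F)\ge q$ by Markov's inequality. Frankston, Kahn, Narayanan and Park~\cite{FKNP} proved that such a function exists with $q=\Omega(p_c(\F)/\log\ell)$, where $\ell\ge2$ bounds the size of the minimal members of $\F$. Park and Pham~\cite{PP} proved the integral version. The version for graphs in terms of expected subgraph counts, known as the second Kahn--Kalai conjecture, was recently proved in~\cite{OAI}, following~\cite{MNSZ,DKP,Tran}.

These results leave open what the logarithm means and when it is needed. It is needed for perfect matchings and Hamilton cycles, and Dubroff~\cite{Dub} showed that there can be an unbounded gap even for non-spanning graphs. It can be removed under extra hypotheses, such as stronger forms of spreadness~\cite{KNP,Spiro} or bounded VC-dimension~\cite{BBDFP,Sha}. In particular, Chen, Han and Luo~\cite{CHL} removed it for $(d,\alpha)$-degenerate hypergraphs of bounded maximum degree.

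In the standard examples the gap comes from coupon collecting. A little below the threshold there are many nearly independent obstacles, such as isolated vertices, and the probability of success is extremely small. Our main theorem makes no hypothesis on the family. It says that whatever the first moment fails to explain is this unlikely.

\begin{theorem}\label{thm:main}
There is an absolute constant $K$ such that the following holds. Let $\F$ be an increasing family with threshold $p_c$, let $0<\varepsilon\le1/2$, and let $L\ge K/\varepsilon^2$. Then there is a $(p_c/L)$-small function $\lambda$ such that
\[
\PP\big(X_{(1-\varepsilon)p_c}\text{ contains a member of $\F$ not covered by }\lambda\big)\le\exp\big(-2^{\varepsilon L/K}\big).
\]
\end{theorem}

Neither $|X|$ nor $\ell$ occurs in this statement. The theorem of~\cite{FKNP} follows from the case $L=\Theta(\log\ell)$; see Section~\ref{sec:note}.

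For hypergraph containment, symmetry makes the splitting unnecessary. Let $k\ge2$, and let $G$ be a $k$-uniform hypergraph with at most $n$ vertices and at least one edge. Write $N(F,G)$ for the number of copies of $F$ in $G$, and put
\[
q(G)=\max_{F}\left(\frac{N(F,G)}{N(F,K_n^{(k)})}\right)^{1/e(F)},
\]
where $F$ ranges over the nonempty subgraphs of $G$ without isolated vertices. Up to a factor of $2$, this is the fractional expectation threshold of $G$ (see~\cite{MNSZ,DKP}). Markov's inequality for the number of copies of $F$ gives $q(G)\le2p_c(G)$. Below, a density larger than $1$ is read as $1$.

\begin{theorem}\label{thm:graphs}
Let $q=q(G)\le p$, and suppose that $\PP(G\subseteq G^{(k)}(n,p))\ge e^{-h}$. Then for every integer $j\ge1$,
\[
\PP\big(G\subseteq G^{(k)}(n,\,p+15\sqrt{pq}+11jq)\big)\ge1-2^{-j}h.
\]
\end{theorem}

So the usual factor $\log e(G)$ can be replaced by $\log h$, and a very weak lower bound on the probability of containing $G$ already bounds the threshold. Since the coefficient of $p$ is $1$, the theorem also gives information about sharp thresholds.

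\begin{corollary}\label{cor}
There is an absolute constant $K$ such that the following hold for every $G$ and every $0<\varepsilon\le1/2$, where $q=q(G)$ and $p_c=p_c(G)$.
\begin{enumerate}
\item If $p_c/q\ge K/\varepsilon^2$, then $\PP\big(G\subseteq G^{(k)}(n,(1-\varepsilon)p_c)\big)\le\exp\big(-2^{\varepsilon p_c/(Kq)}\big)$.
\item The probability of containing $G$ rises from $\varepsilon$ to $1-\varepsilon$ within an interval of length at most $K\sqrt{p_cq}+Kq\log(1/\varepsilon)$.
\item If $m\ge1$ and, with probability at least $1/2$, $G^{(k)}(n,p)$ contains all but at most $m$ edges of some copy of $G$, then $p_c\le p+K\sqrt{pq}+Kq\log(2mk\log n)$.
\end{enumerate}
\end{corollary}

For instance, fix $k$ and consider any sequence of hypergraphs for which the logarithm is needed, so that $p_c=\Omega(q\log n)$. Then the threshold is sharp, and the probability of containment at $(1-\varepsilon)p_c$ is $\exp(-n^{\Omega(\varepsilon)})$. Moreover, embedding all but $n^{o(1)}$ edges requires the same density as embedding the whole hypergraph, up to a factor $1+o(1)$.

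We now show that the bound in Theorem~\ref{thm:main} is tight up to the value of $K$. Let $X$ consist of $\ell$ disjoint parts of size $M$, where $M$ is large in terms of $\ell$, and let $\F$ consist of the sets meeting every part. Then $\mu_p(\F)=(1-(1-p)^M)^\ell$, so $L:=Mp_c=\log\ell+O(1)$. By Markov's inequality, a $(1/M)$-small function covers at most half of the $M^\ell$ transversals. Given $X_p\in\F$, a uniformly random transversal inside $X_p$ is uniform among all transversals. Hence the probability in Theorem~\ref{thm:main} is at least
\[
\tfrac12\mu_{(1-\varepsilon)p_c}(\F)=\exp\big(-\Theta(e^{\varepsilon L})\big).
\]

\medskip
\noindent\textbf{Remarks.}
\begin{itemize}
\item The constants in Theorem~\ref{thm:graphs} do not depend on the uniformity, the degrees or the size of $G$. The proof works for every increasing family generated by one orbit of a permutation group.

\item The sharp threshold criteria of Friedgut and Bourgain~\cite{Fri}, Hatami~\cite{Hat}, and Keevash, Lifshitz, Long and Minzer~\cite{KLLM} start from bounds on the effect of planting a small set. Theorem~\ref{thm:graphs} uses only the subgraph counts that define $q(G)$.

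\item As in the fragmentation arguments of~\cite{ALWZ,FKNP,PP}, we expose the random set in rounds and pass to subsets of a spread set. Those arguments halve the size of what remains to be covered. We instead halve a relative entropy, using a birth-and-death process that is not allowed to leave the family.
\end{itemize}

\section{Spreadness}

Both theorems follow from one statement about spread random sets. Logarithms are natural unless a base is shown. We write $\law(Z)$ for the law of $Z$, and $D(\rho\|\mu)=\sum_A\rho(A)\log(\rho(A)/\mu(A))$ for relative entropy. We use three standard facts: $D$ is jointly convex; it does not increase when the same Markov kernel is applied to both arguments; and $D(\rho\|\mu)\ge-\log\mu(\F)$ when $\rho$ is supported on $\F$.

\begin{definition}
A random set $S\subseteq X$ is \emph{$q$-spread} if $\PP(U\subseteq S)\le q^{|U|}$ for all $U\subseteq X$. For an increasing family $\F$ and $p\in(0,1)$, let
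\[
h_{p,q}(\F)=\min D(\law(Z)\|\mu_p),
\]
where the minimum is over all random pairs $S\subseteq Z\subseteq X$ such that $S$ is $q$-spread and always lies in $\F$. The minimum is attained by compactness. If there is no such pair, we set $h_{p,q}(\F)=\infty$.
\end{definition}

Adding an independent binomial random set to $Z$ shows that $h_{p,q}(\F)$ is non-increasing in $p$. It is also non-increasing in $\F$.

\begin{fact}\label{fact:sym}
Let $\F$ be the property of containing a copy of $G$, and let $q=q(G)$. Then $h_{p,q}(\F)\le-\log\mu_p(\F)$.
\end{fact}

\begin{proof}
Let $Z$ be $G^{(k)}(n,p)$ conditioned on $\F$, so that $D(\law(Z)\|\mu_p)=-\log\mu_p(\F)$. Let $S$ be the edge set of a uniformly random copy of $G$ in $Z$. The law of $S$ is invariant under permutations of the vertices, so $S$ is a uniformly random copy of $G$ in $K_n^{(k)}$. If $U$ is the edge set of a copy of $F$, then by symmetry $\PP(U\subseteq S)=N(F,G)/N(F,K_n^{(k)})\le q^{|U|}$.
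\end{proof}

Here is the general result.

\begin{theorem}\label{thm:ent}
Let $\F$ be an increasing family, let $0<q\le p$, and let $j\ge1$ be an integer. If $p'=p+15\sqrt{pq}+11jq<1$, then
\[
1-\mu_{p'}(\F)\le2^{-j}\,h_{p,q}(\F).
\]
\end{theorem}

The freedom to choose $Z$ is essential. Earlier arguments use the planted set $Z=S\cup X_p$. In the example from the introduction, with $p=t/M$ and $t$ large, the planted set has relative entropy of order $\ell/t$, whereas $h_{p,1/M}(\F)$ has order $\ell e^{-t}$.

Theorem~\ref{thm:graphs} is immediate from Theorem~\ref{thm:ent} and Fact~\ref{fact:sym}. We next deduce the other two statements.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $K=120^2$, and put $p=(1-\varepsilon)p_c$, $q=p_c/L$, $j=\lfloor\varepsilon L/360\rfloor$ and $h=2^j$. Then $q\le p$, $j\ge\max\{1,\varepsilon L/K\}$, and
\begin{equation}\label{eq:room}
p+60\sqrt{pq}+180jq\le p_c.
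\end{equation}
Consider the linear program with a variable $\pi(A,B)\ge0$ for each pair $A\subseteq B\subseteq X$ with $A\in\F$. Its objective is to maximize $\sum\pi(A,B)$ subject to
\[
\sum_{A\supseteq U}\sum_B\pi(A,B)\le q^{|U|}\quad(\emptyset\ne U\subseteq X),\qquad
\sum_A\pi(A,B)\le e^h\mu_p(B)\quad(B\subseteq X).
\]

We claim that the optimum is less than $1/4$. Otherwise some feasible $\pi$ has total mass exactly $1/4$. Then $4\pi$ is the law of a pair $S\subseteq Z$ in which $S\in\F$ is $4q$-spread and $D(\law(Z)\|\mu_p)\le h+\log4\le2^{j+1}$. Let $\bar p=p+3q$, so that $4q\le\bar p\le4p$ and $h_{\bar p,4q}(\F)\le2^{j+1}$. By~\eqref{eq:room},
\[
\bar p+15\sqrt{4q\bar p}+44(j+3)q\le p_c.
\]
Theorem~\ref{thm:ent}, applied with $\bar p$, $4q$ and $j+3$, now gives $\mu_{p_c}(\F)\ge3/4$. This contradiction proves the claim.

By duality there are nonnegative functions $\lambda_0$ and $\varphi$ on $2^X$ such that
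\[
\sum_U\lambda_0(U)q^{|U|}+e^h\,\E\varphi(X_p)<\frac14
\]
and $\sum_{U\subseteq A}\lambda_0(U)+\varphi(B)\ge1$ whenever $A\in\F$ and $A\subseteq B$. The function $\lambda=2\lambda_0$ is $q$-small. If $B$ contains a member of $\F$ that $\lambda$ does not cover, then $\varphi(B)>1/2$. By Markov's inequality this happens for $B=X_p$ with probability at most $e^{-h}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Each part is an application of Theorem~\ref{thm:graphs}, with $K$ sufficiently large.

(1) Take $p=(1-\varepsilon)p_c$ and $j=\lfloor\varepsilon p_c/(22q)\rfloor$, and let $e^{-h}$ be the probability of containment at $p$. Since $p+15\sqrt{pq}+11jq\le p_c$, we get $2^{-j}h\ge1/2$.

(2) Let $p_0\le p_c$ be the density at which the probability is $\varepsilon$. Take $p=\max\{p_0,q\}$, $h=\log(1/\varepsilon)$ and $j=\lceil2\log_2(1/\varepsilon)\rceil$. Then $p\le2p_c$ and $2^{-j}h\le\varepsilon$.

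(3) An independent copy of $G^{(k)}(n,q)$ supplies the missing edges with probability at least $q^m$, and $q\ge n^{-k}$. So the probability of containment at $p+q$ is at least $q^m/2\ge e^{-h}$, where $h=2mk\log n$. Apply the theorem at density $p+q$ with $j=\lceil\log_2(2h)\rceil$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ent}}

We use two classical results. Harris's inequality~\cite{Har} says that under a product measure on $2^X$, an increasing function and a decreasing function have nonpositive covariance. Strassen's theorem~\cite{Str} says that if $\PP(A\in\G)\le\PP(B\in\G)$ for every increasing family $\G$, then the random sets $A$ and $B$ can be coupled so that $A\subseteq B$.

We begin with three lemmas. The first shows that $Z\setminus S$ may be taken to lie in a binomial random set that is independent of $S$.

\begin{lemma}\label{lem:couple}
Let $S\subseteq Z$ be random subsets of $X$, and let $p\in(0,1)$. There is a random triple $(S',Z',W)$ such that $\law(S')=\law(S)$, the set $W$ has law $\mu_p$ and is independent of $S'$, and
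\[
S'\subseteq Z'\subseteq S'\cup W,\qquad D(\law(Z')\|\mu_p)\le D(\law(Z)\|\mu_p).
\]
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the support of $\law(S)$, and fix $\eta\in(0,1)$. Consider the probability measures $\pi$ on $\{(A,B):A\in\mathcal S,\ A\subseteq B\subseteq X\}$ with first marginal $\law(S)$. Write $\rho=f\mu_p$ for the second marginal, and choose $\pi$ to minimize
\[
\Phi(\pi)=(1-\eta)\sum_B\rho(B)\log f(B)+\eta\sum_{A,B}\pi(A,B)\log\frac{\pi(A,B)}{\mu_p(B)}.
\]
Note that $\Phi(\pi)$ equals $D(\rho\|\mu_p)$ minus $\eta$ times the conditional entropy of the first coordinate given the second. Comparing with the law of $(S,Z)$, we see that the minimizer satisfies
\begin{equation}\label{eq:eta}
D(\rho\|\mu_p)\le D(\law(Z)\|\mu_p)+\eta\log|\mathcal S|.
\end{equation}

Every entry of the minimizer is positive. Indeed, moving a small mass $\delta$ from a positive entry $(A,B')$ to a zero entry $(A,B)$ would change $\Phi$ by at most $\eta\delta\log\delta+O(\delta)<0$. Therefore the partial derivative of $\Phi$ in $\pi(A,B)$ depends only on $A$. This means that
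\[
\pi(A,B)=a(A)\,\mu_p(B)\,f(B)^{1-1/\eta}
\]
for some positive numbers $a(A)$. Summing over $A$ gives $f(B)^{1/\eta}=\sum_{A\in\mathcal S,\,A\subseteq B}a(A)$, so $f$ is increasing.

Let $(S',Z')$ have law $\pi$. Given $S'=A$, the law of $Z'$ has a density proportional to $f^{1-1/\eta}$ with respect to the product measure $\law(A\cup X_p)$. This density is decreasing. By the theorems of Harris and Strassen, conditionally on $S'=A$ we can construct $W$ with law $\mu_p$ such that $Z'\subseteq A\cup W$. The conditional law of $W$ does not depend on $A$, so $W$ is independent of $S'$.

Finally, let $\eta\to0$ along a sequence for which the law of $(S',Z',W)$ converges. By~\eqref{eq:eta}, the limit has all the required properties.
\end{proof}

The second lemma concerns the set $S_x$ obtained by keeping each element of $S$ independently with probability $x$. Domination of this kind was proposed by Talagrand~\cite{Tal}. The idea of combining Parseval's identity with spreadness comes from Li's work~\cite{Li} on spread measures. We include the short proof and make no claim of priority for the lemma.

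\begin{lemma}\label{lem:dom}
Let $S$ be $q$-spread, and let $x,p\in(0,1)$ satisfy $p\ge qx/(1-x)$. Then $S_x$ and $X_p$ can be coupled so that $S_x\subseteq X_p$.
\end{lemma}

\begin{proof}
Let $\G$ be an increasing family. Write the multilinear polynomial that agrees with the indicator of $\G$ on $\{0,1\}^X$ as
\[
g(z)=\sum_{U\subseteq X}c_U\prod_{i\in U}(z_i-p).
\]
Parseval's identity gives $\mu_p(\G)=\sum_Uc_U^2(p(1-p))^{|U|}$. Define a random point $z\in\mathbb R^X$ by
\[
z_i=1\quad(i\in S_x),\qquad z_i=\frac{p-x}{1-x}\quad(i\in S\setminus S_x),\qquad z_i=p\quad(i\notin S).
\]
Given $S$, the coordinates are independent with mean $p$, and those in $S$ have variance $\sigma^2=(1-p)^2x/(1-x)$. Note that $q\sigma^2\le p(1-p)$.

Suppose that $S_x\in\G$. Setting the variables in $S_x$ equal to $1$ turns $g$ into a multilinear polynomial that equals $1$ at every Boolean point, and hence everywhere. So $g(z)=1$ in this case. It follows that
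\[
\PP(S_x\in\G)\le\E\,g(z)^2=\sum_Uc_U^2\,\sigma^{2|U|}\,\PP(U\subseteq S)\le\mu_p(\G).
\]
Strassen's theorem completes the proof.
\end{proof}

For $A\in\F$, let $\Piv(A)=\{i\in A:A\setminus\{i\}\notin\F\}$ be the set of \emph{pivotal} elements. Fix $p,s,\kappa>0$ with $pe^{\kappa s}<1$, and for $0\le u\le s$ put
\[
p(u)=pe^{\kappa u},\qquad\alpha(u)=(1+\kappa)\frac{p(u)}{1-p(u)}.
\]
In the \emph{free process} on $2^X$, each absent element is added at rate $\alpha(u)$ and each present element is removed at rate $1$. The \emph{constrained process} on $\F$ is the same, except that pivotal elements are never removed. The third lemma shows that the constraint rarely matters when the initial relative entropy is small.

\begin{lemma}\label{lem:piv}
Let $(Z_u)_{0\le u\le s}$ be the constrained process, started from any law on $\F$. Then
\[
\E\int_0^s|\Piv(Z_u)|\,du\le\frac1\kappa\,D(\law(Z_0)\|\mu_p).
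\]
\end{lemma}

\begin{proof}
Write $\rho=\law(Z_u)$, $\mu=\mu_{p(u)}$ and $f=\rho/\mu$, and let a dot denote differentiation in $u$. Let $R(A,B)$ be the rate of the transition $A\to B$ in the free process. Since $\dot p(u)=\alpha(u)(1-p(u))-p(u)$, the measures $\mu_{p(u)}$ satisfy the forward equation of the free process.

For $u>0$ the function $f$ is positive on $\F$, because every member of $\F$ can be reached from every other by way of $X$. It vanishes outside $\F$. Using $\log y\le y-1$, we have
\begin{align*}
\frac{d}{du}D(\rho\|\mu)&=\sum_{A\in\F}\dot\rho(A)\log f(A)-\sum_{A\subseteq X}f(A)\dot\mu(A)\\
&=\sum_{A,B\in\F}\rho(A)R(A,B)\log\frac{f(B)}{f(A)}-\sum_{A,B\subseteq X}\mu(A)R(A,B)\big(f(B)-f(A)\big)\\
&\le\Big(\sum_{A,B\in\F}-\sum_{A,B\subseteq X}\Big)\mu(A)R(A,B)\big(f(B)-f(A)\big).
\end{align*}
Only transitions that enter or leave $\F$ contribute to the last line. It therefore equals
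\[
-\sum_{A\in\F}\sum_{i\in\Piv(A)}\big(\alpha(u)\mu(A\setminus\{i\})-\mu(A)\big)f(A)=-\kappa\,\E|\Piv(Z_u)|,
\]
where we used $\alpha(u)\mu(A\setminus\{i\})=(1+\kappa)\mu(A)$. The relative entropy is continuous and nonnegative on $[0,s]$, so integrating proves the lemma.
\end{proof}

We now combine the lemmas into one round of the argument. For $W\subseteq X$, let $\F_W=\{A\subseteq X:A\cup W\in\F\}$. This is again an increasing family.

\begin{proposition}\label{prop:round}
Let $p,q\in(0,1)$, $s>q$ and $\kappa>0$, and suppose that
\[
p+(1+1/\kappa)\,p\,(e^{\kappa s}-1)\le r<1.
\]
Then every increasing family $\F$ satisfies $\E\,h_{q/s,\,q}(\F_{X_r})\le h_{p,q}(\F)/\kappa$.
\end{proposition}

\begin{proof}
We may assume that $h=h_{p,q}(\F)$ is finite. By Lemma~\ref{lem:couple} there are random sets with $S\subseteq Z_0\subseteq S\cup W$, where $S\in\F$ is $q$-spread, $W$ has law $\mu_p$ and is independent of $S$, and $D(\law(Z_0)\|\mu_p)\le h$.

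Independently of these sets, give each element of $X$ three independent Poisson clocks on $[0,s]$: a birth clock of rate $\alpha(u)$, and two death clocks of rate $1$. Run the constrained process from $Z_0$ as follows. An absent element is added when its birth clock rings. An element of $S$ obeys its first death clock until it is removed for the first time. In every other case an element obeys its second death clock. When the clock it obeys rings, a present element is removed unless it is pivotal.

Let $Y_u$ be the set of elements of $S$ that are present throughout $[0,u]$. Let $W^*$ consist of $W$ and all elements whose birth clock rings. Then $Z_s\subseteq Y_s\cup W^*$, so
\begin{equation}\label{eq:member}
Y_s\in\F_{W^*}.
\end{equation}

The set $W^*$ is independent of $S$. Its law is $\mu_{p^*}$, where by Bernoulli's inequality
\[
1-p^*=(1-p)e^{-\int_0^s\alpha(u)\,du}=(1-p)\Big(\frac{1-p(s)}{1-p}\Big)^{1+1/\kappa}\ge1-p-(1+1/\kappa)(p(s)-p).
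\]
Thus $p^*\le r$. Since $Y_s\subseteq S$, independence also shows that $Y_s$ is $q$-spread conditionally on any value of $W^*$.

Next we compare $Y_s$ with $S_x$, where $x=e^{-s}$. Let $\omega$ record $S$, $Z_0$, $W$, the birth clocks and the second death clocks. Given $\omega$, the set $Z_u$ is determined by the path $(Y_v)_{v\le u}$. Each element of $Y_u\setminus\Piv(Z_u)$ leaves $Y_u$ at rate $1$, and no other element leaves. So a possible path, specified by its death times, has conditional probability density
\[
\exp\Big(-\int_0^s|Y_u\setminus\Piv(Z_u)|\,du\Big).
\]
If instead all elements of $S$ die independently at rate $1$, the same path has density $\exp(-\int_0^s|Y_u|\,du)$, and the final set is distributed as $S_x$. The relative entropy of the first path law with respect to the second is the expected logarithm of the ratio of these densities. Passing from paths to their final sets gives
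\[
D\big(\law(Y_s\mid\omega)\,\big\|\,\law(S_x\mid S)\big)\le\E\Big[\int_0^s|Y_u\cap\Piv(Z_u)|\,du\,\Big|\,\omega\Big].
\]

Now average over $\omega$ conditionally on $W^*$. Since $S$ is independent of $W^*$, the second argument averages to $\law(S_x)$. Joint convexity and Lemma~\ref{lem:piv} give
\begin{equation}\label{eq:close}
\E\,D\big(\law(Y_s\mid W^*)\,\big\|\,\law(S_x)\big)\le h/\kappa.
\end{equation}

We have $qx/(1-x)=q/(e^s-1)\le q/s$. So Lemma~\ref{lem:dom} provides a Markov kernel that sends each set to a random superset and maps $\law(S_x)$ to $\mu_{q/s}$. Apply this kernel to $Y_s$, and call the result $Z^*$. By~\eqref{eq:member}, conditionally on $W^*$ the pair $Y_s\subseteq Z^*$ is admissible in the definition of $h_{q/s,q}(\F_{W^*})$. Hence by~\eqref{eq:close},
\[
\E\,h_{q/s,\,q}(\F_{W^*})\le\E\,D\big(\law(Z^*\mid W^*)\,\big\|\,\mu_{q/s}\big)\le h/\kappa.
\]
Finally, $p^*\le r$, and enlarging $W^*$ only enlarges $\F_{W^*}$.
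\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
We use Proposition~\ref{prop:round} with two choices of parameters. First take $\kappa=1$ and $s=\sqrt{q/p}\le1$. Since $e^s-1\le2s$, we may take $r=p+4\sqrt{pq}$, and so
\begin{equation}\label{eq:first}
\E\,h_{\sqrt{pq},\,q}\big(\F_{X_{p+4\sqrt{pq}}}\big)\le h_{p,q}(\F).
\end{equation}
Next take $\kappa=2$ and $s=1$. Since $1+\frac32(e^2-1)<11$, every increasing family $\G$ and every $0<a<1/11$ satisfy
\begin{equation}\label{eq:halve}
\E\,h_{q,q}\big(\G_{X_{11a}}\big)\le\tfrac12\,h_{a,q}(\G).
\end{equation}

Let $W_0,\dots,W_j$ be independent binomial random subsets of $X$, where $W_0$ has density $p+4\sqrt{pq}$, $W_1$ has density $11\sqrt{pq}$, and the others have density $11q$. Let $W$ be their union. Note that $(\F_A)_B=\F_{A\cup B}$. We apply~\eqref{eq:first}, then~\eqref{eq:halve} with $a=\sqrt{pq}$, and then~\eqref{eq:halve} another $j-1$ times with $a=q$. This gives
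\[
\E\,h_{q,q}(\F_W)\le2^{-j}h_{p,q}(\F).
\]

Every increasing family $\G$ satisfies $1-\mu_q(\G)\le-\log\mu_q(\G)\le h_{q,q}(\G)$. So if $X_q$ is independent of $W$, then
\[
\PP(W\cup X_q\notin\F)=\E\big[1-\mu_q(\F_W)\big]\le2^{-j}h_{p,q}(\F).
\]
The set $W\cup X_q$ is binomial with density at most $p+15\sqrt{pq}+11(j-1)q+q\le p'$, which completes the proof.
\end{proof}

\section{Additional note}\label{sec:note}

We check that Theorem~\ref{thm:main} implies the main theorem of~\cite{FKNP} in its spread form: if some $q$-spread random member $S$ of $\F$ always has at most $\ell$ elements, then $p_c(\F)=O(q\log(\ell+1))$.

Put $L=p_c/q$ and $p=p_c/2$. We may assume that $L\ge4K$, and we take $\lambda$ from Theorem~\ref{thm:main} with $\varepsilon=1/2$. By Markov's inequality, $\lambda$ covers $S$ with probability at most $1/2$. Let $S'$ and $S''$ be independent copies of $S$ conditioned on not being covered, so that $\PP(U\subseteq S'')\le2q^{|U|}$. The function
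\[
f(W)=\sum_{A\subseteq W}\PP(S'=A)\,p^{-|A|}
\]
satisfies $\E f(X_p)=1$ and
\[
\E f(X_p)^2=\E\,p^{-|S'\cap S''|}\le\E\sum_{U\subseteq S'}2(q/p)^{|U|}\le2^{\ell+1}.
\]
By the Cauchy--Schwarz inequality, $X_p$ contains an uncovered member of $\F$ with probability at least $2^{-\ell-1}$. Comparing with Theorem~\ref{thm:main} gives $L\le2K\log_2(\ell+1)$.

Two questions are not settled here. First, we do not know whether the term $\sqrt{pq}$ in Theorem~\ref{thm:ent} is necessary. Without it, every hypergraph would have a critical window of width $O_\varepsilon(q(G))$, as perfect matchings do. Second, the example in the introduction suggests that for large $j$ the coefficient $11$ might be replaced by $\log2+o(1)$. This would give the asymptotically optimal bound $p_c(\F)\le(1+o(1))\,q\log\ell$.

\end{document}
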